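\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem*{main}{Main Theorem}
\newtheorem*{red}{Reduced Main Theorem}
\newtheorem*{kl1}{Key Lemma 1}
\newtheorem*{kl2}{Key Lemma 2}
\newtheorem*{kl3}{Key Lemma 3}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\hC}{\widehat{\mathbb C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Polynomial Siegel disks: a short proof]{A short proof that polynomial Siegel disks are typically Jordan domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Gaofei Zhang's theorem that a polynomial Siegel disk whose rotation number satisfies $\log a_n=O(\sqrt n)$ is a Jordan domain, has a critical point on its boundary, and varies continuously with the polynomial. The proof works whenever $\log a_n=O(n^\gamma)$ for some $\gamma<1$.
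\end{abstract}

\maketitle

\section{Introduction}

The question whether every Siegel disk of a rational map is bounded by a Jordan curve goes back to Douady and Sullivan \cite{Do1}. For rotation numbers of bounded type it was answered by Douady, Herman and \'Swi\k{a}tek for quadratic polynomials \cite{Do2}, by Zakeri for cubic ones \cite{Za}, by Shishikura for all polynomials, and by Zhang for all rational maps \cite{Zh1}. Shishikura and Yang settled the quadratic case of high type \cite{SY}. Bounds uniform in the rotation number are now known for quadratic polynomials \cite{DL} and for polynomials with all critical points on the boundary of the disk \cite{DLZ}. The last paper still lists the general polynomial case as a conjecture.

For $C>0$ and $0<\gamma<1$, let $\Theta(C,\gamma)$ be the set of irrational numbers $\theta=[a_1,a_2,\dots]\in(0,1)$ with
$$\log a_n\le Cn^\gamma\qquad(n\ge1),$$
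and put $\mathcal E_\gamma=\bigcup_{C>0}\Theta(C,\gamma)$. Almost every $\theta$ lies in $\mathcal E_{1/2}$. Petersen and Zakeri \cite{PZ} treated quadratic polynomials with $\theta\in\mathcal E_{1/2}$, and Zhang \cite{Zh2} extended their result to all degrees. Zhang's theorem is the case $\gamma=1/2$ of the following statement. By the \emph{Riemann map} of a Siegel disk $D$ centered at $0$ we mean the conformal isomorphism $\phi$ from the unit disk $\Delta$ onto $D$ with $\phi(0)=0$ and $\phi'(0)>0$.

\begin{main}
Let $\theta\in\mathcal E_\gamma$ with $0<\gamma<1$, and let $f$ be a polynomial of degree at least two with $f(0)=0$ and $f'(0)=e^{2\pi i\theta}$. Then the Siegel disk $D$ of $f$ at $0$ is a Jordan domain, and $\partial D$ contains a critical point of $f$. If such polynomials $f_k$, of bounded degree and with the same $\theta$, converge to $f$, then the Riemann maps of their Siegel disks converge to that of $D$ uniformly on $\overline\Delta$.
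\end{main}

Periodic Siegel disks are covered by applying the theorem to the return map.

The proof in \cite{Zh2} starts with polynomials whose critical points all lie on $\partial D$. For these it uses Blaschke models, the saddle-node geometry of multicritical circle maps, an area estimate and David homeomorphisms. It reaches the other polynomials through a Thurston-type realization theorem and chains of algebraic curves in parameter space. None of these tools is used here, and neither is the bounded type case. We work in the dynamical plane of the given polynomial, with classical conformal and quasiconformal estimates and Schauder's fixed point theorem. The one deep result we quote is the Herman--Yoccoz linearization theorem. It is needed only after $D$ is known to be a Jordan domain, to find the critical point by Ghys's argument \cite{Gh}.

Here is the idea. Take an invariant curve in $D$ whose distance from the boundary, in the linearizing coordinate, is the size of the $N$-th closest return. Suppose that after a $K$-quasiconformal change of complex structure the curve satisfies real bounds. Then each of its points is surrounded by about $N$ rings of definite modulus, and in the original plane these rings have total modulus about $N/K$. The surgery of \cite{PZ,Zh2} has dilatation of order $(\log a_n)^2$, which can be of order $N$ when $\gamma=1/2$, so this count gives too little. We show that real bounds survive when the dilatation is simply cut off at $K\asymp N^\gamma$. The total modulus is then of order $N^{1-\gamma}$, and the resulting bound on $\phi'$ is integrable up to the boundary.

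Several ingredients are borrowed. It was Shishikura's idea to work with interior invariant curves and to change the complex structure on the preimages of the disks they bound; see \cite[\S3]{Zh1}. Real bounds are obtained by pulling back a shortest interval, following \'Swi\k{a}tek and Herman \cite{Sw,Pe}, and Zhang \cite{Zh1} carried out that argument without a compact family of models. Measuring the exterior of a Siegel disk by widths of curve families is taken from Dudko and Lyubich \cite{DL}. Truncation is a standard device for degenerate Beltrami equations, and our use of the fixed point theorem follows the Leray--Schauder method \cite[Ch.~11]{GT}. What we believe to be new is the truncated structure of \S2.2 and the fact that it gives real bounds.

In \S2 we state a Reduced Main Theorem and derive it from three key lemmas. In \S3 we deduce the Main Theorem. The key lemmas are proved in \S\S4--6. The Appendix states the classical facts that we use, labeled (A1)--(A7).

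\section{Outline of the proof}

Fix $\theta\in\Theta(C,\gamma)$ and a polynomial $f$ of degree $d$ as in the Main Theorem. Let $p_n/q_n$ be the convergents of $\theta$ and let $\delta_n=|q_n\theta-p_n|$. On the upper half plane $\HH$ define $\Phi(z)=\phi(e^{2\pi iz})$, so that $f(\Phi(z))=\Phi(z+\theta)$.

\begin{red}
There are $c>0$ and $N_0$, depending only on $d$, $C$ and $\gamma$, such that for $N\ge N_0$, $\delta_{N+1}<\tau\le\delta_N$ and $x\in\R$,
$$\tau\left|\frac{\Phi'(x+i\tau)}{\Phi(x+i\tau)}\right|\le \exp(-cN^{1-\gamma}).$$
\end{red}

\subsection{Intervals}
An \emph{interval of level $n$} is a closed interval $I\subset\R$ of length $|I|=2\delta_n$. We use only levels $n\ge9$. Write $kI$ for the concentric interval of length $k|I|$, and $I^-,I^+$ for the two components of $7I\setminus I$. By (A1) we have $14\delta_n<\min(\theta,1-\theta)$, so $7I$ and $7I-\theta$ are disjoint modulo $1$.

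Let $\mathcal H$ be the set of increasing $C^1$ diffeomorphisms $h$ of $\R$ with $h(0)=0$ and $h(x+1)=h(x)+1$. For $h\in\mathcal H$ put
$$\kappa_h(I)=\frac{|h(I)|}{\min(|h(I^-)|,|h(I^+)|)},\qquad \kappa(h)=\sup_I\kappa_h(I),$$
where $I$ runs over the intervals of all levels. By \emph{real bounds} we mean a bound on $\kappa(h)$.

Suppose $\kappa(h)\le M$. Then $|h(I)|\le\lambda|h(7I)|$ with $\lambda=M/(M+2)<1$. If $I_n$ denotes the interval of level $n$ with a fixed center, then $7I_{n+6}\subset I_n$ by (A1). Hence
\begin{equation}\label{decay}
|h(I_{n+6j})|\le\lambda^j|h(I_n)|\qquad(j\ge0).
\end{equation}

\subsection{The truncated structure}
For $t>0$ let $\Gamma_t=\Phi(\R+it)$. Let $D_t$ be its interior and $\Omega_t$ its exterior in $\hC$. We identify $\overline\HH/\Z$ with $\overline{D_t}\setminus\{0\}$ by $z\mapsto\Phi(z+it)$. Intervals thus become arcs of $\Gamma_t$, on which $f$ acts by adding $\theta$.

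Let $h\in\mathcal H$ and $K\ge1$. The Beurling--Ahlfors extension (A2) of $h$ is
\begin{equation}\label{BA}
H=\frac{h_++h_-}2+i\,\frac{h_+-h_-}2,\qquad h_\pm(x+iy)=\frac1y\int_0^yh(x\pm s)\,ds .
\end{equation}
It commutes with $z\mapsto z+1$. Let $\nu$ be the Beltrami coefficient with the same argument as $\mu_H=H_{\bar z}/H_z$ and with
$$|\nu|=\min\Big(|\mu_H|,\frac{K-1}{K+1}\Big).$$
We regard $\nu$ as living on $D_t$. Define a Beltrami coefficient $\mu$ on $\hC$ by setting $\mu=(f^j)^*\nu$ at points whose orbit first enters $D_t$ at time $j\ge0$, and $\mu=0$ elsewhere. Its dilatation is at most $K$, and
\begin{equation}\label{inv}
f^*\mu=\mu\ \text{ on }\Omega_t,\qquad \mu=0\ \text{ on }D\setminus D_t .
\end{equation}
We do not claim, or need, that $\mu$ is invariant on $D_t$.

Let $\Psi:\overline{\Omega_t}\to\hC\setminus\Delta$ be the homeomorphism that is quasiconformal in $\Omega_t$ with coefficient $\mu$, fixes $\infty$, and sends $\Phi(it)$ to $1$. Write
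$$\Psi(\Phi(z+it))=e^{2\pi i\tilde h(z)}\quad(-t<\im z\le0),\qquad \tilde h(0)=0 .$$
By \eqref{inv} and Schwarz reflection, $\tilde h$ extends to a univalent function on the strip $|\im z|<t$. So its restriction to $\R$ lies in $\mathcal H$, and (A4) gives
\begin{equation}\label{koebe}
|\tilde h''/\tilde h'|\le4/t\quad\text{on }\R .
\end{equation}
We denote this restriction by $T_{K,t}(h)$, and call the triple $(K,t,h)$ \emph{consistent} if $T_{K,t}(h)=h$. For a consistent triple, comparing $I$ with $I\pm2\delta_n$ by means of \eqref{koebe} gives
\begin{equation}\label{deep}
\kappa_h(I)\le e^8\quad\text{whenever $I$ has level $n$ and }\delta_n\le t .
\end{equation}

\subsection{The key lemmas}
Let $(K,t,h)$ be consistent. Then the maps $H$ on $\overline{D_t}\setminus\{0\}$ and $\frac1{2\pi i}\log\Psi$ on $\overline{\Omega_t}\setminus\{\infty\}$ agree on $\Gamma_t$. Together they form a homeomorphism
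$$G:\C\setminus\{0\}\to\C/\Z .$$
For an interval $I$ of any level, put $\eps(I)=\frac18\min(|h(I^-)|,|h(I^+)|)$ and
$$R_I=\{w\in\C:\ \eps(I)<\dist(w,h(I))<2\eps(I)\}.$$
Let $\chi_I$ be the continuous function on $\C$ that equals $1$ inside this ring, equals $0$ outside it, and is an affine function of $\dist(w,h(I))$ on it. The support of $\chi_I$ projects injectively to $\C/\Z$, because its real parts lie in $h(7I)$. So we may define the \emph{test function}
$$u_I=\chi_I\circ G .$$
It vanishes near $0$ and $\infty$, and is continuous and of class $W^{1,2}$ on the sphere. On $\Gamma_t$ it equals $1$ on $I$ and $0$ outside $7I$.

Let $E_\mu(u)$ be the Dirichlet integral of $u$ over $\hC$ in the complex structure $\mu$. Thus
$$E_\mu(u)=\int\langle A_\mu\nabla u,\nabla u\rangle ,$$
where $A_\mu$ is a symmetric matrix whose eigenvalues are the dilatation of $\mu$ and its reciprocal, and whose eigenvectors depend only on $\arg\mu$. In particular $\int|\nabla u|^2\le KE_\mu(u)$.

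\begin{kl1}
For each $M\ge1$ there is $c_M\ge1$, depending only on $M$, $C$ and $\gamma$, with the following property. If $(K,t,h)$ is consistent and $\kappa(h)\le M$, then every interval $I$ of level $n$ satisfies
$$E_\mu(u_I)\le16\kappa_h(I)+10+c_M\,n^\gamma/K .$$
\end{kl1}

\begin{kl2}
There is $M_0\ge e^8$, depending only on $d$, with the following property. Let $(K,t,h)$ be consistent and let $n\ge9$. If
\begin{equation}\label{hyp}
E_\mu(u_I)\le16\kappa_h(I)+11
\end{equation}
for all $I$ of level $n$, then $\kappa_h(I)\le M_0$ for all $I$ of level $n$.
\end{kl2}

\begin{kl3}
Let $K\ge1$, $0<\tau\le1$ and $M\ge e^8$. There is a consistent triple $(K,t,h)$ with $\tau\le t\le1$ and $\kappa(h)<2M$, such that $t=\tau$ if $\kappa(h)\le M$.
\end{kl3}

\subsection{Proof of the Reduced Main Theorem from the key lemmas}
Let $N\ge9$ and $\delta_{N+1}<\tau\le\delta_N$. Take $M_0$ from Key Lemma 2, and apply Key Lemma 3 with
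$$M=M_0,\qquad K=c_{2M_0}N^\gamma .$$
Since $\kappa(h)<2M_0$, Key Lemma 1 gives \eqref{hyp} at all levels $n\le N$. So $\kappa_h(I)\le M_0$ at these levels, by Key Lemma 2. The same bound holds at levels $n>N$ by \eqref{deep}, because there $\delta_n<\tau\le t$. Therefore $\kappa(h)\le M_0$, and consequently $t=\tau$.

Let $I_n$ be the interval of level $n$ centered at $x$. Put $\lambda=M_0/(M_0+2)$, choose $j$ with $8M_0\lambda^j\le1$, and let $s=6(j+1)$. By \eqref{decay},
$$2\eps(I_{n+s})\le|h(I_{n+6j})|\le\lambda^j|h(I_n)|\le8M_0\lambda^j\eps(I_n)\le\eps(I_n).$$
Hence the rings $G^{-1}(R_{I_n})$, for $n=9,\,9+s,\,9+2s,\dots$ up to $N$, are disjoint. Each separates the arc $I_N\subset\Gamma_\tau$ from $\{0,\infty\}$. By \eqref{hyp} we have $\int|\nabla u_{I_n}|^2\le K(16M_0+11)$, so (A5) shows that the sum $m$ of their moduli satisfies
$$m\ge\frac{N-8}{sK(16M_0+11)}\ge c'N^{1-\gamma},$$
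with $c'>0$ depending only on $d$, $C$ and $\gamma$.

The points $w=\Phi(x+i\tau)$ and $w'=\Phi(x+\tau/2+i\tau)$ lie on the arc $I_N$, and $\Phi$ is univalent on the disk of radius $\tau$ about $x+i\tau$. Once $e^{2\pi m}\ge32$, (A4) and (A5) give
$$\tfrac29\,\tau|\Phi'(x+i\tau)|\le|w-w'|\le32\,e^{-2\pi m}|w| .$$
The theorem follows with $c=\pi c'$ and a suitable $N_0$. \qed

\section{Proof of the Main Theorem}

\emph{The boundary is a Jordan curve.} Let $N\ge N_0$ and $0<\tau'<\tau\le\delta_N$. Integrating the Reduced Main Theorem along a vertical segment and using (A1), we get
\begin{equation}\label{tail}
\left|\log\frac{\Phi(x+i\tau')}{\Phi(x+i\tau)}\right|\le\eta_N:=\sum_{n\ge N}\log(1+a_{n+2})\exp(-cn^{1-\gamma}).
\end{equation}
The series converges, so $\eta_N\to0$. Hence $\phi$ extends continuously to $\overline\Delta$, and it maps the unit circle onto $\partial D$.

Suppose $\Phi(x)=\Phi(x+s)$ with $x,s$ real. Applying the iterates of $f$ gives the same equality at every point $x+k\theta$, hence at every real point. By the maximum principle $\phi(w)=\phi(e^{2\pi is}w)$ on $\Delta$, so $s\in\Z$. Thus $\phi:\overline\Delta\to\overline D$ is a homeomorphism.

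\smallskip
\emph{The critical point.} This step is Ghys's argument \cite{Gh}. Suppose $\partial D$ contains no critical point. Since $f$ is injective on $\overline D$, it is then injective on a neighborhood of $\overline D$. Conjugate $f$ by a conformal map of $\hC\setminus\overline D$ onto $\hC\setminus\overline\Delta$, and reflect in the unit circle. The result is an analytic circle diffeomorphism with rotation number $\theta$.

As $q_n$ grows at least exponentially, we have $a_{n+1}=O(q_n)$, so $\theta$ is Diophantine. By (A7) the diffeomorphism is analytically conjugate to a rotation. Therefore $f$ has an invariant Jordan curve surrounding $\overline D$. By the maximum principle the iterates of $f$ are bounded inside this curve. This is impossible, because $\partial D$ lies in the Julia set.

\smallskip
\emph{Continuity.} Let $f_k\to f$ as in the statement, with Riemann maps $\phi_k$. Since the degrees are bounded, \eqref{tail} holds with the same $\eta_N$ for all $k$. The maps $\phi_k/\phi_k'(0)$ are bounded and equicontinuous on each disk $|w|\le e^{-2\pi\delta_N}$ by (A4). By \eqref{tail} they are bounded and equicontinuous on $\overline\Delta$. Moreover $f_k$ has a critical point near any given critical point of $f$, and that point is not in $\phi_k(\Delta)$. So $\phi_k'(0)$ is bounded, by the $1/4$-theorem.

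Choose $\zeta_k\in\partial\Delta$ with $f_k'(\phi_k(\zeta_k))=0$. Every subsequence has a further subsequence along which $\phi_k\to\varphi$ uniformly on $\overline\Delta$ and $\zeta_k\to\zeta$. Then $f'(\varphi(\zeta))=0\ne f'(\varphi(0))$. So $\varphi$ is nonconstant, hence univalent on $\Delta$, and it satisfies $f(\varphi(w))=\varphi(e^{2\pi i\theta}w)$. It follows that $\varphi(\Delta)\subset D$ and that $\phi^{-1}\circ\varphi$ commutes with an irrational rotation. Thus $\varphi(w)=\phi(rw)$ for some $0<r\le1$. The critical point $\varphi(\zeta)$ is not in $D$, so $r=1$. Hence $\phi_k\to\phi$ uniformly on $\overline\Delta$. \qed

\section{Proof of Key Lemma 1}

Write $\eps=\eps(I)$, $\chi=\chi_I$ and $L=|h(35I)|$. In this section $A\lesssim B$ means that $A/B$ is bounded in terms of $M$, $C$ and $\gamma$.

\smallskip
\emph{The effect of truncation.} We have $|\nabla\chi|=1/\eps$ on $R_I$, so
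$$\int_\C|\nabla\chi|^2=\frac{2\eps|h(I)|+3\pi\eps^2}{\eps^2}\le16\kappa_h(I)+10 .$$
On $\Omega_t$ the map $G$ is conformal for $\mu$. So the part of $E_\mu(u_I)$ coming from $\Omega_t$ equals the integral of $|\nabla\chi|^2$ over the lower half plane.

On $D_t$ we use the coordinate $z\in\HH$. The matrix $A_\nu$ has the same eigenvectors as $A_{\mu_H}$. Truncation lowers the larger eigenvalue, and raises the smaller one at most to $1/K$. Hence
$$A_\nu\le A_{\mu_H}+K^{-1}\,\mathrm{Id}.$$
Since $H$ is conformal for $\mu_H$, the term $A_{\mu_H}$ contributes the integral of $|\nabla\chi|^2$ over $\HH$. Altogether,
$$E_\mu(u_I)\le16\kappa_h(I)+10+\frac1K\int_\HH|\nabla(\chi\circ H)|^2 .$$
It remains to show that the last integral is $\lesssim n^\gamma$.

\smallskip
\emph{Comparison of lengths.} We claim that $L\lesssim\eps$. Tile $\R$ by translates of $I$. Each of $I^\pm$ consists of three consecutive tiles. Since $\kappa(h)\le M$, from any tile we can step one, two or three tiles in a prescribed direction while dividing the $h$-length by at most $3M$. Starting from any tile of $35I$ and stepping towards $I^+$, we land in $I^+$ after at most $35$ steps. So $L\le35(3M)^{35}|h(I^+)|$. The same holds for $I^-$, which proves the claim.

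\smallskip
\emph{The support.} Put $\ell(x,y)=h(x+y)-h(x-y)$. From \eqref{BA} we read off
$$|\re H(x+iy)-h(x)|\le\im H(x+iy),\qquad \im H(x+iy)\ge\tfrac14\,\ell(x,y/2).$$
Suppose $\chi(H(x+iy))\ne0$. Then $\im H(x+iy)<2\eps$, and the first inequality gives $\dist(h(x),h(I))<4\eps$. So $x\in7I$. If we had $y\ge28\delta_n$, the second inequality would give $\im H(x+iy)\ge\frac14|h(7I)|\ge4\eps$. Hence $\chi\circ H$ vanishes outside the rectangle $7I\times[0,28\delta_n]$. For $(x,y)$ in this rectangle, $[x-y,x+y]\subset35I$.

\smallskip
\emph{The integral.} We have
$$\partial_xh_\pm=\pm\frac{h(x\pm y)-h(x)}y,\qquad \partial_yh_\pm=\frac{h(x\pm y)-h_\pm}y .$$
Each of these is at most $\ell(x,y)/y$ in absolute value, so $\|DH\|^2\le2\ell^2/y^2$. For $y\le28\delta_n$, Fubini's theorem gives $\int_{7I}\ell(x,y)\,dx\le2yL$. Writing $\ell^*(y)=\max_{x\in7I}\ell(x,y)$, we obtain
$$\int_\HH|\nabla(\chi\circ H)|^2\le\frac2{\eps^2}\int_0^{28\delta_n}\!\!\int_{7I}\frac{\ell(x,y)^2}{y^2}\,dx\,dy\le\frac{4L}{\eps^2}\int_0^{28\delta_n}\ell^*(y)\,\frac{dy}y .$$
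Here $\ell^*\le L$ throughout, and $\ell^*(y)\le\lambda^jL$ for $y\le\delta_{n+6j}$ by \eqref{decay}. By (A1) and the condition on $\theta$, we have $\log(\delta_m/\delta_{m+6})\lesssim m^\gamma$. So the right side is at most
$$\frac{4L^2}{\eps^2}\Big(\log28+\sum_{j\ge0}\lambda^j\log\frac{\delta_{n+6j}}{\delta_{n+6j+6}}\Big)\lesssim\sum_{j\ge0}\lambda^j(n+6j)^\gamma\lesssim n^\gamma .$$
This proves Key Lemma 1. \qed

\section{Proof of Key Lemma 2}

All intervals called $I$ in this section have level $n$. We write $\Gamma=\Gamma_t$ and $\Omega=\Omega_t$, and give $\Omega$ the complex structure $\mu$. Note that $f^{-1}(\Omega)\subset\Omega$, and that $f:f^{-1}(\Omega)\to\Omega$ is holomorphic by \eqref{inv}.

Let $W(I)$ be the modulus of the family of arcs in $\Omega$ joining $I$ to $\Gamma\setminus7I$. By Dirichlet's principle, $W(I)$ is at most the Dirichlet integral over $\Omega$ of any continuous $W^{1,2}$ function on $\overline\Omega$ that equals $1$ on $I$ and $0$ on $\Gamma\setminus7I$.

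\smallskip
\emph{Step I. Comparing $W$ and $\kappa_h$.} There is an increasing function $\Lambda$, depending only on $d$, such that
\begin{equation}\label{compare}
W(I)\le16\kappa_h(I)+11,\qquad \kappa_h(I)\le\Lambda(W(I)).
\end{equation}
The first inequality follows from \eqref{hyp}, using the function $u_I$.

For the second, we first check that $h(7I)$ is not almost the whole circle. The map $g=\Psi\circ f\circ\Psi^{-1}$ is holomorphic on $\Psi(f^{-1}(\Omega))$, apart from a pole of order $d$ at $\infty$, and $|g|\to1$ at the boundary. So $|g(w)|\le|w|^d$ by the maximum principle. Near the unit circle $g(e^{2\pi ih(z)})=e^{2\pi ih(z+\theta)}$, and comparing normal derivatives gives $h'(x+\theta)\le d\,h'(x)$. Since $7I$ and $7I-\theta$ are disjoint modulo $1$,
$$|h(7I)|\le d\,|h(7I-\theta)|\le d\,(1-|h(7I)|),\qquad\text{so}\quad |h(7I)|\le\frac d{d+1}.$$
Now $W(I)$ is the modulus of a disk with four marked boundary points. It is therefore a universal increasing function of the cross-ratio
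$$X=\frac{\sin(\pi|h(I)|)\,\sin(\pi|h(7I)|)}{\sin(\pi|h(I^-)|)\,\sin(\pi|h(I^+)|)},$$
and it tends to infinity with $X$. Each sine is comparable to its argument, with constants depending only on $d$. So $\kappa_h(I)/X$ is bounded in terms of $d$, and \eqref{compare} follows.

\smallskip
\emph{Step II. Pulling back once.} Let $\omega(I)<1$ be the largest harmonic measure of $7I$ in $\Omega$, seen from a critical value of $f$ in $\Omega$. There are at most $d$ such critical values, counting $\infty$. We claim that
\begin{align}
W(I-\theta)&\le d\,\big(16\Lambda(W(I))+11\big),\label{rough}\\
W(I-\theta)&\le\frac{W(I)}{1-\omega(I)}.\label{fine}
\end{align}
On $\Gamma$, the function $u_I\circ f$ equals $1$ on $I-\theta$ and $0$ outside $7I-\theta$. By \eqref{inv}, its Dirichlet integral over $\Omega$ is at most $d\,E_\mu(u_I)$. So \eqref{rough} follows from \eqref{hyp} and \eqref{compare}.

To prove \eqref{fine}, identify $\Omega$ conformally with $\HH$ so that $7I$ becomes the positive real axis. The harmonic measure of this axis at $v$ is $1-\arg v/\pi$. Hence the sector
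$$S=\{0<\arg z<\alpha\},\qquad\alpha=\pi(1-\omega(I)),$$
contains no critical value. The branch of $f^{-1}$ that takes $7I$ to $7I-\theta$ thus extends to a conformal map of $S$ onto a domain $S'\subset\Omega$. Every arc in $\Omega$ from $I-\theta$ to $\Gamma\setminus(7I-\theta)$ has an initial piece in $S'$ whose image under $f$ joins $I$ to the ray $\arg z=\alpha$, endpoints included. So $W(I-\theta)$ is at most the modulus of the family of arcs in $S$ from $I$ to that ray. That modulus is at most $(\pi/\alpha)W(I)$, because $re^{i\beta}\mapsto re^{i\pi\beta/\alpha}$ is a $(\pi/\alpha)$-quasiconformal map of $S$ onto $\HH$ fixing the positive axis. This proves \eqref{fine}.

\smallskip
\emph{Step III. Pulling back a shortest interval.} Among all intervals of length $4\delta_n$, let $J$ have the shortest image under $h$. Given $I$, by (A1) there is $0\le k<q_{n+1}$ with $I+k\theta\subset J$ modulo $1$. The intervals $(I+k\theta)^\pm$ have length $6\delta_n$, so their images are at least as long as $h(J)$. Thus $\kappa_h(I+k\theta)\le1$, and $W(I+k\theta)\le27$ by \eqref{compare}.

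The arcs $7I+j\theta$, $1\le j\le k$, have length $14\delta_n$, and their centers are at least $\delta_n$ apart by (A1). So they cover no point of $\Gamma$ more than $15$ times, and
$$\sum_{j=1}^k\omega(I+j\theta)\le15d .$$
Now pass from $I+j\theta$ to $I+(j-1)\theta$ for $j=k,\dots,1$. If $\omega(I+j\theta)>1/2$, use \eqref{rough}; this happens at most $30d$ times. Otherwise use \eqref{fine}, with $(1-\omega)^{-1}\le e^{2\omega}$; the product of all these factors is at most $e^{30d}$. It follows that $W(I)$ is bounded in terms of $d$ alone. By \eqref{compare}, so is $\kappa_h(I)$. \qed

\section{Proof of Key Lemma 3}

Let $\mathcal K$ be the set of $h\in\mathcal H$ with
$$h'(x)\le e^{4|x-y|/\tau}h'(y)\qquad\text{for all }x,y\in\R .$$
This set is convex and contains the identity. It is compact in the $C^1$ topology, because $\log h'$ is periodic, is $(4/\tau)$-Lipschitz, and vanishes somewhere. The function $\kappa$ is continuous on $\mathcal K$, since
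$$|\log\kappa(h_1)-\log\kappa(h_2)|\le2\sup|\log h_1'-\log h_2'| .$$
By \eqref{koebe}, $T_{K,t}$ maps $\mathcal K$ into itself for every $t\in[\tau,1]$.

We check that $T_{K,t}(h)$ is continuous in $(t,h)\in[\tau,1]\times\mathcal K$. Let $(t_k,h_k)\to(t,h)$. By \eqref{BA} the derivatives of the extensions converge locally uniformly in $\HH$, and hence so do the truncated coefficients. If the orbit of a point never meets $D$, all the $\mu_k$ vanish at that point. Suppose instead that the orbit first meets $D$ at $\Phi(x+iy)$, with $y\ne t$. For large $k$, it enters $D_{t_k}$ at that same time if $y>t$, and never enters $D_{t_k}$ if $y<t$. The remaining points form a null set. Hence $\mu_k\to\mu$ almost everywhere.

By (A3), the normalized quasiconformal homeomorphisms $F_k$ of $\hC$ with coefficients $\mu_k$ converge uniformly to the one with coefficient $\mu$. So the parametrized Jordan curves $x\mapsto F_k(\Phi(x+it_k))$ converge uniformly to the corresponding curve for $(t,h)$. The map $\Psi_k$ is $F_k$ followed by a conformal map of the exterior of this curve. Rad\'o's theorem (A3) therefore shows that $T_{K,t_k}(h_k)\to T_{K,t}(h)$ uniformly. As $\mathcal K$ is compact, the convergence holds in $C^1$.

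Choose a continuous function $\sigma:[0,\infty)\to[\tau,1]$ that equals $\tau$ on $[0,M]$ and $1$ on $[2M,\infty)$. By Schauder's theorem (A6), the map
$$h\mapsto T_{K,\sigma(\kappa(h))}(h)$$
has a fixed point $h\in\mathcal K$. Put $t=\sigma(\kappa(h))$. Then $(K,t,h)$ is consistent, and $t=\tau$ if $\kappa(h)\le M$. If we had $\kappa(h)\ge2M$, then $t=1$, and \eqref{deep} would give $\kappa(h)\le e^8\le M$, a contradiction. So $\kappa(h)<2M$. \qed

\section{Appendix}

These are the classical results quoted above.

\smallskip\noindent
(A1) \emph{Continued fractions} (see \cite{Kh}). We have $\delta_n=a_{n+2}\delta_{n+1}+\delta_{n+2}$, so $\delta_{n+2}<\delta_n/2$ and $\delta_n/\delta_{n+1}<1+a_{n+2}$. Also $\delta_1\le\min(\theta,1-\theta)$. For $n\ge1$, the points $j\theta$, $0\le j<q_{n+1}$, cut $\R/\Z$ into arcs of lengths $\delta_n$ and $\delta_n+\delta_{n+1}$ (the three-distance theorem).

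\smallskip\noindent
(A2) \emph{Beurling--Ahlfors} \cite[Ch.~IV]{Ah}. If $h$ is an increasing bi-Lipschitz homeomorphism of $\R$, then \eqref{BA} extends $h$ to a homeomorphism of $\overline\HH$ which is a quasiconformal $C^1$ diffeomorphism of $\HH$.

\smallskip\noindent
(A3) \emph{Convergence of uniformizations} \cite[Ch.~V]{Ah}, \cite[Theorem 2.11]{Po}. Each measurable $\mu$ with $\|\mu\|_\infty<1$ is the Beltrami coefficient of a unique quasiconformal homeomorphism of $\hC$ fixing $0,1,\infty$. If $\sup_k\|\mu_k\|_\infty<1$ and $\mu_k\to\mu$ almost everywhere, these homeomorphisms converge uniformly. If parametrized Jordan curves converge uniformly to a parametrized Jordan curve, then the conformal maps of $\hC\setminus\overline\Delta$ onto their exteriors, normalized at $\infty$, converge uniformly on $\hC\setminus\Delta$ (Rad\'o).

\smallskip\noindent
(A4) \emph{Koebe} \cite[Ch.~1]{Po}. Let $g$ be univalent on the disk of radius $r$ about $z$. Then $|g''(z)/g'(z)|\le4/r$ and $|g(z+r/2)-g(z)|\ge\frac29r|g'(z)|$, and the image contains the disk of radius $r|g'(z)|/4$ about $g(z)$. The univalent functions on $\Delta$ with $g(0)=0$ and $g'(0)=1$ form a compact family.

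\smallskip\noindent
(A5) \emph{Rings} \cite[Chs.~I, III]{Ah}. Give $\{1<|z|<R\}$ the modulus $\frac1{2\pi}\log R$. If a continuous $W^{1,2}$ function $u$ equals $0$ and $1$ on the two complementary components of a ring, the modulus of the ring is at least $1/\int|\nabla u|^2$. If disjoint rings separate $\{w,w'\}$ from $\{0,\infty\}$ and their moduli add up to $m$, then by the inequalities of Gr\"otzsch and Teichm\"uller,
$$e^{2\pi m}\le16\Big(1+\frac{|w|}{|w-w'|}\Big).$$

\smallskip\noindent
(A6) \emph{Schauder} \cite[Theorem 11.1]{GT}. A continuous self-map of a nonempty compact convex subset of a Banach space has a fixed point.

\smallskip\noindent
(A7) \emph{Linearization.} Let $\theta$ be Diophantine, that is, $q_{n+1}=O(q_n^\beta)$ for some $\beta$. A holomorphic germ with multiplier $e^{2\pi i\theta}$ is linearizable \cite{Si}, so the Siegel disks in the Main Theorem exist. An analytic circle diffeomorphism with rotation number $\theta$ is analytically conjugate to a rotation \cite{He,Yo}.

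\end{document}
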